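\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\KK}[1]{\operatorname{K3}^{[#1]}}
\DeclareMathOperator{\oH}{H}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\SU}{SU}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

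\title{Mukai's inequality for modular vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a slope stable modular vector bundle of rank $r$ on a fourfold $X$ of type $\KK2$. We show that either $\Delta(E)\geq\frac{r^2}{12}\mathsf c_2(X)$, or $\Delta(E)=\frac{r(r-1)}{12}\mathsf c_2(X)$ and $E$ is atomic, rigid and determined by its slope. We classify the bundles of the second kind. On manifolds of type $\KK n$, for every $n$, we prove a sharp lower bound for the discriminant of the stable bundles that follow $X$ in all its deformations. The bound is attained exactly by the deformations of O'Grady's rigid bundles.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The theory of sheaves on a K3 surface rests on an inequality of Mukai \cite{Muk87}: the Mukai vector of a stable bundle has square at least $-2$. The stable bundles of negative square are rigid, they are determined by their Mukai vectors, and one knows which vectors occur. On an irreducible holomorphic symplectic manifold $X$ of higher dimension, a comparable theory is expected only for special sheaves. Three classes have been singled out:
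\begin{itemize}
\item the \emph{projectively hyper-holomorphic} bundles of Verbitsky \cite{Ver96}, which follow $X$ along twistor lines;
\item the \emph{modular} sheaves of O'Grady \cite{OG22}, defined by a condition on the discriminant;
\item the \emph{atomic} sheaves of Beckmann \cite{Bec25} and Markman \cite{Mar24}, which carry an extended Mukai vector $\tilde v$.
\end{itemize}

Much of the work on these sheaves concerns constructions; see the survey \cite{OG26a}. To a spherical bundle $F$ on a K3 surface $S$, O'Grady attaches a rigid bundle $F[n]^+$ on $S^{[n]}$. He proves that on suitable general polarised manifolds its deformations are the only stable bundles with their invariants \cite{OG22,OG24}, and he asks how far this list of rigid bundles is from being complete. Bundles with moduli are constructed in \cite{Mar24,Bot24a,Bot24b,Fat24,OG26b}.

Fatighenti and Onorati \cite{FO} study the Schur functors of the quotient bundle $\mQ$ on the Fano variety of lines of a cubic fourfold. They observe that $\Sym^m\mQ$ is stable, atomic and rigid, although $\tilde v^2>0$ for $m>1$. Their examples also show why Mukai's proof does not extend: $\chi(E,E)$ now involves $\Ext^2(E,E)$, which can be arbitrarily large. This leaves open whether Mukai's inequality has an analogue, and whether a negative square still forces rigidity. We answer the first question for manifolds of type $\KK n$, and the second for $n=2$.
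\medskip

Let $X$ be of type $\KK n$, with $n\geq2$, and let $q$ be its Beauville--Bogomolov--Fujiki form. We allow twisted vector bundles, and \emph{stable} always means slope stable. A bundle $E$ of rank $r$ has \emph{slope} $B(E)=c_1(E)/r$ and discriminant
\[ \Delta(E)=c_1(E)^2-2r\ch_2(E). \]
We call $E$ \emph{strongly modular} if $\Delta(E)$ remains a Hodge class on all deformations of $X$. This holds if $E$ is atomic, or if $\Delta(E)\in\QQ\mathsf c_2(X)$, and for $n=2$ it is the same as being modular. For such a bundle we define $d(E)\in\QQ$ by
\[ \int_X\Delta(E)\,x^{2n-2}=d(E)\,\frac{r^2}{12}\int_X\mathsf c_2(X)\,x^{2n-2}\qquad\text{for all }x\in\oH^2(X,\QQ). \]
We let $k(E)$ be the least positive integer $k$ such that $q(kB(E),\cdot)$ is integral on $\oH^2(X,\ZZ)$. In this notation Bogomolov's inequality is $d(E)\geq0$, while Mukai's inequality on a K3 surface is $d(E)\geq1-1/r^2$.

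\begin{theorem}\label{thmA}
Let $X$ be of type $\KK n$, let $\omega$ be a K\"ahler class, and let $E$ be an $\omega$-stable strongly modular bundle. Put $k=k(E)$. Then $d(E)\geq1-1/k^2$. More precisely, exactly one of the following holds.
\begin{enumerate}
\item We have $d(E)=1-1/k^2$. In this case $E$ has rank $k^n$, and $(X,\PP(E))$ is a deformation of $(S^{[n]},\PP(F[n]^+))$ for a spherical bundle $F$ of rank $k$. No other $\omega$-stable strongly modular bundle has the same slope and the same value of $d$.
\item We have
\[ d(E)\geq1-\frac{n^2}{(n-1)(n+3)}\cdot\frac1{k^2}. \]
\end{enumerate}
\end{theorem}

The first case occurs for all $n$ and $k$. Thus O'Grady's bundles are characterised by an extremal property, and they are unique on every $X$ and for every K\"ahler class. For fourfolds we obtain a complete classification below the threshold $d=1$.

\begin{theorem}\label{thmB}
Let $X$ be of type $\KK2$, let $\omega$ be a K\"ahler class, and let $E$ be an $\omega$-stable modular bundle of rank $r$ with $d(E)<1$. Then $r=c^2$ for an integer $c\geq1$, and
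\[ \Delta(E)=\frac{r(r-1)}{12}\,\mathsf c_2(X),\qquad \oH^*(X,\mathcal{E}nd_0(E))=0. \]
The bundle $E$ is atomic, and it is the only $\omega$-stable modular bundle with its slope and with $d<1$. The class $\xi=c_1(E)/c$ satisfies the following conditions, where $\oH_2(X,\ZZ)$ is embedded in $\oH^2(X,\QQ)$ by $q$:
\begin{enumerate}
\item $\xi\in\oH_2(X,\ZZ)$ and $q(\xi)\equiv-\frac52(c-1)^2\pmod{2c}$;
\item if $c\in\{5,10,15,30\}$, then $\xi\notin5\oH_2(X,\ZZ)$.
\end{enumerate}
Conversely, suppose that $\omega^\perp\cap\NS(X)=0$. Then every pair $(c,\xi)$ satisfying $(1)$ and $(2)$ comes from such a bundle, which is untwisted if $\xi$ is of type $(1,1)$.
\end{theorem}

For an atomic bundle on a fourfold of type $\KK2$, with $\tilde v=(r,c_1,\ast)$, one has $\tilde v^2=\frac52(d-1)r^2$. So a stable atomic bundle satisfies
\[ \tilde v^2\geq0\qquad\text{or}\qquad\tilde v^2=-\tfrac52\,r, \]
and in the second case it is rigid. The threshold is optimal, because $\bigwedge^2\mQ$ has $d=1$ and is not rigid. The list in Theorem~\ref{thmB} is larger than O'Grady's: for instance, it contains a bundle of rank $400$ on the Fano variety of lines (Example~\ref{ex:400}).
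\medskip

Both results come from a generic vanishing theorem, Theorem~\ref{thm:spectral}. We deform $(X,E)$ to a Beauville--Mukai system and show that the Fourier--Mukai transform of $E$ is a single Cohen--Macaulay sheaf, supported on a Lagrangian cycle $L$. The part of $L$ lying over a general line of the base is an effective curve class of square $\frac{n+3}2(d(E)-1)r^2$. The known shape of the Mori cone then bounds $d(E)$. The finer statements need a bound on the multiplicity of a Lagrangian plane in $L$, which is Proposition~\ref{prop:mult}.

Several ideas are borrowed. The cycle $L$ is an analogue of the spectral cover of a bundle on an elliptic fibration \cite{FMW}. The opposite passage, from particular Lagrangians to stable bundles, is due to Bottini \cite{Bot24a,Bot24b}; see also \cite{HS26b}. Our proof of generic vanishing follows Hacon's method \cite{Hac}, with Verbitsky's vanishing argument \cite{Ver07} as input. The action of the untwisted transform on cohomology was studied in \cite{ADM,Bec23}.
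\medskip

{\bf Plan of the paper.}
Section~\ref{sec:prel} collects what we need on cones of curves and on twisted modular bundles. Section~\ref{sec:FM} sets up the Fourier--Mukai transform, and Section~\ref{sec:spectral} proves generic vanishing. Section~\ref{sec:planes} deals with Lagrangian planes. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:A} and~\ref{sec:B}. Section~\ref{sec:ex} contains examples.

\section{Preliminaries}\label{sec:prel}

\subsection{Lattices and cones of curves}
Let $X$ be of type $\KK n$. We put $\Lambda=\oH^2(X,\ZZ)$ and identify $\oH_2(X,\ZZ)$ with $\Lambda^\vee\subset\Lambda_\QQ$, so that $x\cdot R=q(x,R)$. The lattice $\Lambda$ is even, it contains three orthogonal hyperbolic planes, and $\Lambda^\vee/\Lambda$ is cyclic of order $2n-2$.

We use \emph{Eichler's criterion} in the following form, see \cite[Proposition~3.3]{GHS} and \cite[Section~9]{Mar11}. Two primitive vectors of $\Lambda^\vee$ with the same square and the same class in $\Lambda^\vee/\Lambda$ lie in the same monodromy orbit. Moreover, every vector is orthogonal to some hyperbolic plane in $\Lambda$.

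\begin{proposition}\label{prop:cones}
Let $Y$ be projective of type $\KK n$, such that $\NS(Y)$ has rank two and contains a non-zero isotropic class. Let $R\in\oH_2(Y,\ZZ)$ be the primitive generator of an extremal ray of the Mori cone, with $q(R)<0$.
\begin{enumerate}
\item Either $q(R)\geq-\frac{n^2}{2n-2}$ or $q(R)=-\frac{n+3}2$.
\item If $q(R)=-\frac{n+3}2$, then $R$ has order two in $\Lambda^\vee/\Lambda$. The exceptional locus of the contraction of $R$ is a single Lagrangian $P\cong\PP^n$, whose lines have class $R$. The Mukai flop $Y^+$ of $P$ is projective, and under the Hodge isometry $\oH^2(Y,\ZZ)=\oH^2(Y^+,\ZZ)$ the lines of the dual plane $P^+$ have class $-R$.
\item If $n=2$ and $q(R)\neq-\frac52$, then the exceptional locus is a divisor $D$ which is a $\PP^1$-bundle over a K3 surface. Its class is a positive multiple of $R$, and the reflection in $D$ preserves $\Lambda$.
\end{enumerate}
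Finally, if $n=2$, then every Hodge class in $\oH_2(Y,\ZZ)$ of square $-\frac52$ lies in the Mori cone up to sign.
\end{proposition}

\begin{proof}
Write $\Lambda=\mathbf v^\perp$ in Markman's rank $24$ extension, with $\mathbf v^2=2n-2$. By \cite[Theorem~1]{BHT}, the Mori cone is generated by classes of non-negative square together with the projections to $\Lambda_\QQ$, suitably signed, of all algebraic $\mathbf a$ with $\mathbf a^2\geq-2$ and $|(\mathbf a,\mathbf v)|\leq n-1$. Such a projection has square $\mathbf a^2-(\mathbf a,\mathbf v)^2/(2n-2)$. This gives $(1)$ and the last assertion. It also shows that in case $(2)$ the class $\pm R$ is the projection of some $\mathbf a$ with $\mathbf a^2=-2$ and $(\mathbf a,\mathbf v)=n-1$, so $R$ has order two.

By \cite[Theorem~3]{Bak}, $R$ is then the class of a line in a Lagrangian plane $P$. We check that nothing else is contracted. Since it has an isotropic class, $Y$ is a moduli space of stable objects on a twisted K3 surface (\cite{Mar14}, \cite[Proposition~4.1]{Huy17}, \cite[Theorem~1.2]{BM}). As $R$ is primitive, the lattice of the wall is $\ZZ\mathbf a+\ZZ\mathbf v$, and it has no isotropic vectors. After spherical twists we may assume that $\mathbf v$ is minimal \cite[Proposition~6.8]{BM}. Then $\mathbf v=\mathbf s+\mathbf t$, where $\mathbf s,\mathbf t$ are the classes of the two spherical objects that are stable on the wall \cite[Section~3]{Bak}. These classes form a basis of the lattice and span its effective cone. So every strictly semistable object is an extension of these two objects. As $(\mathbf s,\mathbf t)=n+1$, the extensions form one $\PP^n$. Consequently $Y^+$ is projective over the target of the contraction.

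For $(3)$ see \cite{HT,vGK}.
\end{proof}

\subsection{The extended Mukai lattice}\label{sec:LLV}
Let $\widetilde\oH=\QQ\alpha\oplus\oH^2(X,\QQ)\oplus\QQ\beta$. Its form $(\cdot,\cdot)$ extends $q$; the vectors $\alpha,\beta$ are isotropic and orthogonal to $\oH^2$, and $(\alpha,\beta)=-1$. The LLV algebra $\mathfrak{so}(\widetilde\oH)$ acts on $\oH^*(X,\QQ)$. Cup product with $x\in\oH^2$ corresponds to the operator $e_x$ with $e_x\alpha=x$, $e_xy=q(x,y)\beta$ and $e_x\beta=0$. The subalgebra $\mathfrak{so}(\oH^2)$ acts by derivations, and a class remains Hodge on all deformations exactly when it is $\mathfrak{so}(\oH^2)$-invariant. An object $M$ is \emph{atomic} if its Mukai vector $v(M)=\ch(M)\sqrt{\td_X}$ has the same annihilator as a non-zero vector $\tilde v\in\widetilde\oH$.

Put $u_x=\exp(e_x)\alpha=\alpha+x+\frac12q(x)\beta$. The subring generated by $\oH^2$ embeds equivariantly in $\Sym^n\widetilde\oH$, with $e^x\mapsto u_x^n/n!$, and over $\CC$ its image is spanned by the $n$-th powers of isotropic vectors. Taking the Mukai pairing with these powers, each $v\in\oH^*(X,\QQ)$ defines a homogeneous polynomial function $\mathsf P_v$ of degree $n$ on the isotropic cone of $\widetilde\oH_\CC$, characterised by
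\[ \mathsf P_v(u_x)=\int_Xv\,e^{-x}. \]
If $M$ is atomic, then $\mathsf P_{v(M)}(u)$ is a multiple of $(u,\tilde v)^n$.

Let $\Phi_0$ be a derived auto-equivalence of a projective $X$. By Taelman's theorem \cite{Tae}, there is a Hodge isometry $\varphi$ of $\widetilde\oH$ such that $\Phi_0$ conjugates the LLV algebra as $\varphi$ does, and acts on the above subring as $\pm\Sym^n\varphi$. Since $\Phi_0$ preserves the Mukai pairing, we get
\begin{equation}\label{eq:Taelman}
\mathsf P_{\Phi_0(v)}(\varphi u)=\pm\mathsf P_v(u).
\end{equation}

\subsection{Twisted modular bundles}
A class $\eta\in\oH^2(X,\mO_X)$ defines a gerbe by the exponential sequence, together with a topological trivialisation of it. So an $\eta$-twisted holomorphic bundle has an underlying smooth bundle, whose Chern character we use \cite{HuS}. For $B\in\oH^2(X,\QQ)$ we say \emph{$B$-twisted} when $\eta=B^{0,2}$. If $M$ is $B$-twisted, then $e^{-B}\ch(M)$ is a sum of Hodge classes, and a twisted bundle $E$ is always $B(E)$-twisted. Tensoring with a smooth line bundle changes $B(E)$ by an integral class and does not change $\PP(E)$.

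To a subsheaf $E'\subset E$ of rank $0<r'<r$ we attach $\zeta=rc_1(E')-r'c_1(E)\in\NS(X)$. Then $E$ is $\omega$-stable if and only if $q(\zeta,\omega)<0$ for all these classes.

The next statement is due to Verbitsky and Markman, see \cite{Ver96} and \cite[Section~6]{Mar20}.

\begin{proposition}\label{prop:deform}
Let $E$ be an $\omega$-stable strongly modular bundle on $X$. Fix a parallel transport operator $\oH^2(X,\ZZ)\to\oH^2(X_1,\ZZ)$ and a K\"ahler class $\omega_1$ on $X_1$ with $\omega_1^\perp\cap\NS(X_1)=0$. Then $E$ deforms, along a path inducing this operator, to an $\omega_1$-stable twisted bundle on $X_1$. Two such bundles $E,E'$ of the same slope can be deformed together, keeping the dimensions of $\Ext^i(E,E')$ constant. Moreover $e^{-B(E)}\ch(E)$ is $\mathfrak{so}(\oH^2)$-invariant.
\end{proposition}

\begin{proof}
We recall the argument. The bundle $E$ has a Hermite--Einstein connection \cite{Per}, whose central curvature we take to be harmonic. As $\Delta(E)$ is $\SU(2)$-invariant, so is the trace-free curvature \cite[Theorem~2.5]{Ver96}. The same connection therefore makes $E$ a stable twisted bundle on each fibre of the twistor family. The cohomology of the hyper-holomorphic bundle $E^\vee\otimes E'$ has constant dimension \cite[Section~8]{Ver96}.

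On a very general fibre all line bundles have degree zero. There $E$ has no subsheaves of intermediate rank, so it is stable for every K\"ahler class, and we may continue along any twistor line. In this way we reach a manifold with trivial Picard group. The twistor line of $\omega_1$ also contains such a manifold. In a component of the marked moduli space, any two of these are joined by a chain of twistor lines meeting at manifolds with trivial Picard group \cite{Huy12}. On such a manifold $e^{-B(E)}\ch(E)$ is invariant under the algebras $\mathfrak{su}(2)$ of all K\"ahler classes, and these generate $\mathfrak{so}(\oH^2)$.
\end{proof}

By the last assertion there are complex numbers $s_1,\dots,s_n$, which we call the \emph{roots} of $E$, such that
\begin{equation}\label{eq:roots}
\int_Xv(E)\,e^{x-B(E)}=\frac r{n!}\prod_{i=1}^n\Big(\frac{q(x)}2+s_i\Big),\qquad\text{that is,}\qquad \mathsf P_{v(E)}(u)=\frac{(-1)^nr}{n!}\prod_{i=1}^n(u,u_{B(E)}+s_i\beta).
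\end{equation}
All the roots of $\mO_X$ are equal to $\frac{n+3}4$, see \cite{NW,Bec23}. The degree four part of $v(E)e^{-B(E)}/r$ is $\mathsf c_2(X)/24-\Delta(E)/2r^2$. Comparing with $\mO_X$, we find that the average of the roots is
\begin{equation}\label{eq:s}
s(E):=\frac1n\sum_is_i=\frac{n+3}4\,\big(1-d(E)\big).
\end{equation}

\subsection{Vanishing and stability}
The following lemma is proved for line bundles in \cite{Ver07}.

\begin{lemma}\label{lem:van}
Let $E$ and $F$ be $\omega$-stable strongly modular bundles with the same twist. If $q(B(E)-B(F),\omega)<0$, then $\Ext^i(F,E)=0$ for $i<n$.
\end{lemma}

\begin{proof}
Give $V=F^\vee\otimes E$ the product of the Hermite--Einstein connections. Primitive $(1,1)$-forms are $\SU(2)$-invariant, so the curvature of $V$ is the sum of an invariant form $\Theta$ and a constant multiple of $\omega\cdot\mathrm{id}$. The bundle $\bigwedge^{0,*}$ is the spinor bundle of the Ricci-flat metric. On $V$-valued $(0,i)$-forms the Weitzenb\"ock formula for the Dolbeault Laplacian reads
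\[ 2\square=\nabla^*\nabla+\operatorname{cl}(\Theta)+\mu(i-n). \]
Here $\operatorname{cl}$ is Clifford multiplication, and $\mu$ is a positive multiple of $q(B(E)-B(F),\omega)$.

Clifford multiplication by the three K\"ahler forms integrates to a parallel action of $\SU(2)$ on $\bigwedge^{0,*}$. It commutes with $\nabla^*\nabla$. It also commutes with $\operatorname{cl}(\Theta)$, because the invariant $2$-forms are the centraliser of $\mathfrak{sp}(1)$ in $\mathfrak{so}(4n)$. The Weyl element $w$ maps $\bigwedge^{0,i}$ onto $\bigwedge^{0,2n-i}$. So if $\psi$ is harmonic of degree $i$, then $\square w\psi=\mu(n-i)w\psi$. For $i<n$ this eigenvalue is negative, hence $\psi=0$.
\end{proof}

Suppose that $X$ is projective of Picard rank two. Let $f\in\NS(X)$ be non-zero and nef, let $A$ be ample, and put $\omega_\epsilon=f+\epsilon A$. We say that $E$ is \emph{$f$-stable} if it is $\omega_\epsilon$-stable for all small $\epsilon>0$. The next lemma is a version of O'Grady's results on suitable polarisations \cite[Section~3]{OG22}.

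\begin{lemma}\label{lem:suitable}
\begin{enumerate}
\item If $q(\zeta,f)<0$ for all subsheaves of intermediate rank, then $E$ is $f$-stable.
\item Suppose that $q(f)=0$. Given $r$ and $d$, there is $\epsilon_0>0$ such that every strongly modular bundle with these invariants which is $\omega_\epsilon$-stable for one $\epsilon<\epsilon_0$ is $f$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
For each polarisation the degrees of the classes $\zeta$ are bounded above. This gives $(1)$, since $q(\zeta,f)\leq-1$. It also shows that only finitely many $\zeta$ destabilise along a compact segment of ample classes. So if stability changes along a segment, then $E$ is semistable for some $\omega$ on it and has a saturated subsheaf $E'$ with $\zeta\neq0$ and $q(\zeta,\omega)=0$. We have
\[ \frac{\Delta(E)}r=\frac{\Delta(E')}{r'}+\frac{\Delta(E/E')}{r-r'}-\frac{\zeta^2}{rr'(r-r')}. \]
Multiply by $\omega^{2n-2}$ and apply Bogomolov's inequality to $E'$ and $E/E'$. We get $-N\leq q(\zeta)<0$, with $N$ depending only on $n$, $r$ and $d$. A rank two lattice with an isotropic vector has only finitely many such $\zeta$. This proves $(2)$.
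\end{proof}

\section{The Fourier--Mukai transform}\label{sec:FM}

\subsection{Reduction to a Beauville--Mukai system}\label{sec:reduction}
Let $S_0$ be a K3 surface with $\Pic(S_0)=\ZZ H$ and $H^2=2n-2$. All the curves in $|H|=\PP^n$ are integral. Let $\pi\colon J\to\PP^n$ be their compactified Jacobian of degree zero, that is, the moduli space with Mukai vector $(0,H,1-n)$. It is of type $\KK n$ and has Picard rank two.

The class $f=\pi^*\mO(1)$ corresponds to $(0,0,\pm1)$, so it is primitive in $\Lambda^\vee$. The class $\ell_0$ of a line in the zero section is, up to sign, the projection of $v(\mO_{S_0})$. Hence
\[ f\cdot\ell_0=1,\qquad q(\ell_0)=-\tfrac{n+3}2,\qquad \ell_0\text{ has order two in }\Lambda^\vee/\Lambda. \]
The rational transcendental Hodge structure $T$ of $J$ is irreducible of rank $21$. As the rank is odd, its endomorphism field is totally real, and so its only Hodge isometries are $\pm\mathrm{id}$.

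Let $E$ be a stable strongly modular bundle on some $X$. By Eichler's criterion there is a parallel transport to $J$ after which the slope $B=B(E)$ satisfies
\begin{equation}\label{eq:U}
B\perp U,\qquad\text{where }U=\ZZ f\oplus\ZZ g\subset\Lambda,\quad q(g)=0,\quad q(f,g)=1.
\end{equation}
Apply Proposition~\ref{prop:deform} with $\omega_1=\omega_\epsilon$, for $\epsilon$ small and irrational. By Lemma~\ref{lem:suitable}, $E$ deforms to an $f$-stable bundle on $J$.

From now on we fix $B\in\oH^2(J,\QQ)$ satisfying \eqref{eq:U}, and we let $k$ be the least positive integer with $kB\in\Lambda^\vee$.

\subsection{The twisted equivalence}
Arinkin \cite{Ari} extends the Poincar\'e bundle to a maximal Cohen--Macaulay sheaf $\mP_0$ on $J\times_{\PP^n}J$, flat over both factors. It induces an auto-equivalence $\Phi_0$ of $D^b(J)$, see also \cite{ADM}. Twisted versions are constructed in \cite[Theorem~3.3]{Bot24b} and \cite{HS26a}. We recall the construction because we need it in a family.

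\begin{proposition}\label{prop:FM}
There are a projective manifold $Y$ of type $\KK n$, a fibration $Y\to\PP^n$ isomorphic to $\pi$ locally over the base, and a twisted sheaf $\mP$ on $J\times_{\PP^n}Y$ locally isomorphic to $\mP_0$, which induces an equivalence
\[ \Phi\colon D^b(J,B)\longrightarrow D^b(Y). \]
Under a parallel transport $\oH^*(Y,\ZZ)=\oH^*(J,\ZZ)$ preserving $f$, the functors $\Phi$ and $\Phi_0$ have the same action on Mukai vectors.
\end{proposition}

\begin{proof}
The relative generalised Jacobian $\mathcal G$ acts on $J$ and is identified with $\Pic^0(J/\PP^n)$. Its Lie algebra is $R^1\pi_*\mO_J$. Since $R^i\pi_*\mO_J=\Omega^i_{\PP^n}$ by \cite{Mat}, we have $\oH^2(J,\mO_J)=\oH^1(\PP^n,R^1\pi_*\mO_J)$. Represent $\eta=B^{0,2}$ by a cocycle $(a_{ij})$ on a Stein cover $(U_i)$ of $\PP^n$. For $t\in\CC$, reglue the sets $\pi^{-1}(U_i)$ by the translations $\exp(\pm ta_{ij})$. This gives the Tate--Shafarevich family $Y_t$ of \cite{Mar14}, with $Y_0=J$. Its members are K\"ahler by \cite[Theorem~A]{Aba}.

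Translating the second factor by a section $\gamma$ of $\mathcal G$ tensors $\mP_0$ with the line bundle on the first factor corresponding to $\gamma$ \cite[Lemma~6.5]{Ari}. The line bundles $\exp(ta_{ij})$ define the gerbe of $t\eta$. So, for the right choice of sign, the copies of $\mP_0$ glue to a holomorphic family of $(-t\eta)$-twisted sheaves $\mP_t$ on $J\times_{\PP^n}Y_t$. There is no obstruction from the base, because $\oH^2(\PP^n\times\CC,\mO^*)=0$.

Put $Y=Y_1$ and $\mP=\mP_1$. All fibres of $\pi$ are Lagrangian, so $T$ restricts to zero on each of them. As $B\in f^\perp=T\oplus\QQ f$, the class $\eta$ comes from $\oH^1(\PP^n,R^1\pi_*\QQ)$. The twist $Y$ is therefore torsion, and it is projective by \cite[Theorem~5.19]{AR}. Being an equivalence is a condition on convolutions of kernels which is local over $\PP^n$, so $\Phi$ is an equivalence.

Finally, $\eta$ is represented by an anti-holomorphic form, so the twist can be undone by real analytic transition functions. The family $\mP_t$ then becomes a coherent real analytic sheaf, flat over $t$. It has a finite locally free resolution over a neighbourhood of $0\leq t\leq1$, see \cite{AH}. Hence $\ch(\mP_t)$ is constant, and the last assertion follows from Grothendieck--Riemann--Roch.
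\end{proof}

\subsection{The action on cohomology}
Let $\varphi$ be the isometry attached to $\Phi_0$ in Section~\ref{sec:LLV}. Up to shift, both $\Phi_0$ and its inverse send a general point to a line bundle of degree zero on a smooth fibre, which has Mukai vector $f^n$. Up to sign, the functions $\mathsf P_v$ of a point and of $f^n$ are $(u,\beta)^n$ and $(u,f)^n$. So \eqref{eq:Taelman} gives $\varphi(\beta)=\pm f$ and $\varphi(f)=\pm\beta$. We choose the sign of $\varphi$ so that $\varphi(\beta)=f$. Since $\Phi_0$ is linear over $\PP^n$, the isometry $\varphi$ commutes with $e_f$, and this forces $\varphi(f)=-\beta$.

We have $(u_B,f)=0$ and $(u_B,\beta)=-1$. Therefore
\[ \varphi(u_B)=-(\lambda+t_0\beta)\qquad\text{with}\quad\lambda\in\oH^2(Y,\QQ),\quad t_0\in\QQ,\quad q(\lambda)=0,\quad q(\lambda,f)=1. \]
Let $F$ be an $f$-stable strongly modular bundle of rank $r$, slope $B+tf$ and roots $s_i$. Since $u_{B+tf}=u_B+tf$, equations \eqref{eq:Taelman} and \eqref{eq:roots} give
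\begin{equation}\label{eq:main}
\int_Yv(\Phi(F))\,e^x=\pm\frac r{n!}\prod_{i=1}^n\big(q(x,\lambda-s_if)+t_0+t\big)\qquad\text{for all }x\in\oH^2(Y,\CC).
\end{equation}

\begin{lemma}\label{lem:lattice}
We have $\NS(Y)_\QQ=\QQ\lambda\oplus\QQ f$. There is a sign $\varepsilon$ such that the lattice of Hodge classes in $\oH_2(Y,\ZZ)$ is
\[ N=\{\,c\ell_0+\varepsilon cB+jf\ :\ c\in k\ZZ,\ j\in\ZZ\,\}. \]
In particular $f\cdot R\in k\ZZ$ for all $R\in N$.
\end{lemma}

\begin{proof}
Let $R\subset Y$ be a curve. For some $b\in\QQ$ we have $\mathsf P_{v(\mO_R)}(u)=\pm(u,\beta)^{n-1}(u,R+b\beta)$. So the function attached to $M=\Phi^{-1}(\mO_R)$ is $\pm(u,f)^{n-1}(u,z)$, where $z=\varphi^{-1}(R+b\beta)$. Now $e^{-B}v(M)$ is a sum of Hodge classes, and $\exp(e_B)$ fixes $f$. It follows that $\exp(-e_B)z$ lies in $\QQ\alpha\oplus\NS(J)_\QQ\oplus\QQ\beta$. As $(z,f)=0$, the vector $z$ is a combination of $u_B$, $f$ and $\beta$. Hence $R\in\QQ\lambda\oplus\QQ f$. Since $Y$ is projective and fibred, it has Picard rank at least two, and the first claim follows.

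The Hodge isometry $\varphi$ acts as $\pm\mathrm{id}$ on $T$ and preserves $T^\perp$. So the $T$-components of $\lambda$ and $B$ agree up to a sign $\varepsilon$. As $q(\lambda,f)=1$, we get $\lambda\in\ell_0+\varepsilon B+\QQ f$. If $c\ell_0+\varepsilon cB+jf$ is integral, then pairing with $f$ gives $c\in\ZZ$. By \eqref{eq:U}, integrality then means that $j\in\ZZ$ and $cB\in\Lambda^\vee$.
\end{proof}

For $R\in\NS(Y)_\QQ$ with $f\cdot R>0$ we write
\begin{equation}\label{eq:sR}
R=(f\cdot R)\,(\lambda-s(R)f),\qquad\text{so that}\qquad s(R)=-\frac{q(R)}{2(f\cdot R)^2}.
\end{equation}

\begin{lemma}\label{lem:atomic}
Let $M\in D^b(Y)$ be atomic, and suppose that $\Phi^{-1}(M)$ is a shift of a non-zero twisted bundle $F$. Then $F$ is atomic and strongly modular. If $M$ has rank zero, then $B(F)\in B+\QQ f$.
\end{lemma}

\begin{proof}
By Section~\ref{sec:LLV} and Proposition~\ref{prop:FM}, $F$ is atomic with vector $z=\varphi^{-1}\tilde v(M)$. Since $F$ has non-zero rank, $\mathsf P_{v(F)}(\beta)\neq0$, and so $(z,\beta)\neq0$. Up to a scalar we can then write $z=\exp(e_y)(\alpha+s\beta)$. Thus $e^{-y}v(F)$ is $\mathfrak{so}(\oH^2)$-invariant. This shows that $y=B(F)$ and that $\Delta(F)$ is invariant. If $M$ has rank zero, then $\mathsf P_{v(F)}(f)=0$ by \eqref{eq:Taelman}, so $q(y,f)=0$. As $y-B\in\NS(J)_\QQ$, the last claim follows.
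\end{proof}

\section{The spectral cycle of a modular bundle}\label{sec:spectral}

\begin{thm}\label{thm:spectral}
Let $E$ be an $f$-stable strongly modular bundle on $J$, of rank $r$ and slope $B$. Then $G=\Phi(E)[n]$ is a Cohen--Macaulay sheaf of dimension $n$ on $Y$. Its support cycle $L$ is Lagrangian, and
\begin{equation}\label{eq:L}
\int_Lx^n=r\prod_{i=1}^nq(x,\lambda-s_if)\qquad\text{for all }x\in\oH^2(Y,\CC).
\end{equation}
In particular the curve class
\begin{equation}\label{eq:C}
C:=L\cdot f^{n-1}=r\,(\lambda-s(E)f)
\end{equation}
is effective.
\end{thm}

\begin{proof}
The sheaf $\mP$ is flat over $Y$ with fibres of dimension $n$. So $\Phi(E)$ is locally a complex of free modules in degrees $0,\dots,n$.

Let $A$ be a sufficiently ample line bundle on $Y$. Then $W=Rp_{J*}(\mP\otimes p_Y^*A)$ is a twisted bundle, whose formation commutes with base change. The projection formula gives $W^\vee=\Phi^{-1}(A^{-1})$ and
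\[ \oH^i(Y,\Phi(E)\otimes A)=\Ext^i(W^\vee,E). \]
Line bundles are atomic \cite{Bec25,Mar24}, so $W^\vee$ is strongly modular by Lemma~\ref{lem:atomic}.

On a smooth fibre, $W$ is the Fourier--Mukai transform of an ample line bundle. It is simple, and its pull-back by an isogeny is a direct sum of copies of an anti-ample line bundle \cite[Proposition~3.11]{Muk81}. So $W^\vee$ restricts to a stable bundle with ample determinant. It follows that $W^\vee$ is $f$-stable, by Lemma~\ref{lem:suitable}, and that $q(B(W^\vee),f)>0=q(B,f)$. Lemma~\ref{lem:van}, applied to $\omega_\epsilon$ with $\epsilon$ small, now gives
\[ \oH^i(Y,\Phi(E)\otimes A)=0\qquad\text{for }i<n. \]

For $A$ sufficiently ample this group is the space of sections of the globally generated sheaf $\mathcal H^i(\Phi(E))\otimes A$. Hence $\Phi(E)$ is concentrated in degree $n$, and $G$ is a sheaf of projective dimension at most $n$. By \eqref{eq:main} its Hilbert polynomial has degree at most $n$. The Auslander--Buchsbaum formula shows that $G$ is Cohen--Macaulay of dimension $n$.

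The part of degree $n$ of \eqref{eq:main} is \eqref{eq:L}, where the sign is fixed by taking $x=f$. Differentiating at $x=f$ gives \eqref{eq:C}, and $C$ is effective because $f$ is base point free. Finally, the symplectic form $\sigma$ of $Y$ is orthogonal to $f$ and $\lambda$ by Lemma~\ref{lem:lattice}. So \eqref{eq:L} gives $\int_L\sigma\bar\sigma\omega^{n-2}=0$ for a K\"ahler form $\omega$. The integrand is non-negative and vanishes only where $\sigma|_L$ does. Hence $L$ is Lagrangian.
\end{proof}

\section{Lagrangian planes}\label{sec:planes}

\subsection{The numerical condition}

\begin{lemma}\label{lem:congr}
Let $c$ be a positive multiple of $k$ and put $\xi=cB$. There is a class $R\in N$ with $f\cdot R=c$, $q(R)=-\frac{n+3}2$ and of order two in $\Lambda^\vee/\Lambda$ if and only if
\[ \xi\equiv(c-1)\ell_0\pmod\Lambda\qquad\text{and}\qquad q(\xi)\equiv-\tfrac{n+3}2(c-1)^2\pmod{2c}. \]
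\end{lemma}

\begin{proof}
Write $R=c\ell_0+\varepsilon\xi+jf$ with $j\in\ZZ$. It has order two exactly when $R\equiv\ell_0$ modulo $\Lambda$. As $2\ell_0\in\Lambda$, this is the first congruence. If it holds, then $\varepsilon q(\ell_0,\xi)\equiv(1-c)q(\ell_0)$ modulo $\ZZ$, and so
\[ q(R)=c^2q(\ell_0)+2c\varepsilon q(\ell_0,\xi)+q(\xi)+2cj\equiv q(\ell_0)+q(\xi)-(c-1)^2q(\ell_0)\pmod{2c}. \]
Therefore some $j$ gives $q(R)=q(\ell_0)$ if and only if the second congruence holds.
\end{proof}

\subsection{The bundles attached to a plane}
In the rest of this section we assume that $Y$ contains a plane $P$ as in Proposition~\ref{prop:cones}(2), with line class $R$. We put $c=f\cdot R$. Then $c>0$, and $P\to\PP^n$ is finite of degree $c^n$.

\begin{lemma}\label{lem:Fj}
For $j\in\ZZ$, the object $F_j=\Phi^{-1}(\mO_P(j))[-n]$ is an $f$-stable atomic twisted bundle of rank $c^n$, and $\oH^*(\mathcal End_0(F_j))=0$. All its roots are equal to $\frac{n+3}{4c^2}$. There is $a\in\QQ$ such that
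\[ B(F_j)=B+\frac{j-a}c\,f\qquad\text{for all }j. \]
\end{lemma}

\begin{proof}
For local freeness and stability we argue as in \cite{Bot24b}. If $x\in J$, then $\Phi(\mO_x)$ is a Cohen--Macaulay sheaf of dimension $n$ whose support meets $P$ in a finite set. So $\Ext^i(\mO_P(j),\Phi(\mO_x))$ vanishes for $i\neq n$, which means that $F_j$ is a bundle in degree zero.

Its restriction to a general fibre is a sum of $c^n$ distinct line bundles of degree zero, indexed by a fibre of $P\to\PP^n$. A saturated subsheaf with $q(\zeta,f)\geq0$ would restrict to the sum of a proper non-empty subset of them, invariant under monodromy. This is impossible, because $P$ is irreducible. So $F_j$ is $f$-stable by Lemma~\ref{lem:suitable}.

The sheaf $\mO_P(j)$ is atomic \cite[Theorem~1.8]{Bec25}, so Lemma~\ref{lem:atomic} applies. By Riemann--Roch,
\[ \int_Yv(\mO_P(j))\,e^x=\frac1{n!}\Big(x\cdot R+j+\frac{n+1}2\Big)^n. \]
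Comparing with \eqref{eq:main} gives the roots and the slope. Finally, $\Ext^*(\mO_P,\mO_P)\cong\oH^*(\PP^n,\CC)$ by \cite{HuT}. This has the same dimension as $\oH^*(J,\mO_J)$, so the trace-free part of $\Ext^*(F_j,F_j)$ is zero.
\end{proof}

\subsection{The multiplicity of a plane}
Let $p\colon\widetilde Y\to Y$ be the blow-up of $P$, and let $p^+\colon\widetilde Y\to Y^+$ be the map to the Mukai flop. The exceptional divisor $\Xi\subset P\times P^+$ is the point--hyperplane incidence variety. We write $h$ and $h^+$ for its two hyperplane classes. Then
\begin{equation}\label{eq:flop}
\Xi|_\Xi=-h-h^+\qquad\text{and}\qquad p^{+*}x=p^*x+(x\cdot R)\,\Xi\quad\text{for }x\in\oH^2(Y,\QQ).
\end{equation}
Let $E$, $G$ and $L$ be as in Theorem~\ref{thm:spectral}. Write $L=mP+L'$, where $P$ is not a component of $L'$. Let $\widetilde L'$ be the strict transform of $L'$, and put
\[ e=h^{n-1}\cdot\Xi\cdot\widetilde L'. \]
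The model for the next result is the following fact: for a non-trivial irreducible local system of rank $m$ on a punctured projective line, the codimensions of the local invariants add up to at least $2m$.

\begin{proposition}\label{prop:mult}
Suppose that $E$ is not isomorphic to any $F_j$. Then $e\geq m$. If $a\in\ZZ$, then $e\geq2m$.
\end{proposition}

\begin{proof}
\emph{Step 1: vanishing.} We apply Lemma~\ref{lem:van} to $E$ and $F_j$, in both orders. For $i<n$ we get
\begin{equation}\label{eq:van}
\Ext^i(\mO_P(j),G)=0\quad\text{if }j>a,\qquad\qquad\Ext^i(G,\mO_P(j))=0\quad\text{if }j<a.
\end{equation}
If $a\in\ZZ$, both groups also vanish for $i=0$ and $j=a$, since $E$ and $F_a$ are non-isomorphic stable bundles of the same slope.
\smallskip

\emph{Step 2: restriction to a line.} An analytic neighbourhood $V$ of $P$ in $Y$ is isomorphic to a neighbourhood of the zero section of $T^*P$, see for example \cite[Section~2]{Bak}. Let $\rho\colon V\to P$ be the projection. For a line $\ell\subset P$ put $V_\ell=\rho^{-1}(\ell)$; we shrink $V$ when needed.

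The variety $\Xi$ is homogeneous of dimension $2n-1$, and $\Gamma=\Xi\cap\widetilde L'$ has dimension $n-1$ or is empty. So for general $\ell$:
\begin{itemize}
\item the set $\{(x,\Pi)\in\Xi:x\in\ell\}$ meets $\Gamma$ in finitely many points;
\item the set $\{(x,\Pi)\in\Xi:x\in\ell\subset\Pi\}$, of dimension $n-1$, does not meet $\Gamma$.
\end{itemize}
By the first property $V_\ell$ meets $L$ properly. As $G$ is Cohen--Macaulay, its derived restriction to $V_\ell$ is a sheaf $G_\ell$ of pure dimension one, with cycle $m\ell+L'\cdot V_\ell$. We claim that
\begin{equation}\label{eq:line}
\Hom(\mO_\ell(j),G_\ell)=0\quad\text{if }j\geq a,\qquad\qquad\Hom(G_\ell,\mO_\ell(j))=0\quad\text{if }j\leq a.
\end{equation}
Let $\iota\colon P\to Y$ be the inclusion. Since $P$ and $V_\ell$ are transverse, the first group is $\oH^0(P,\iota^!G(-j)\otimes^{\mathbf L}\mO_\ell)$. By the Koszul resolution of $\ell$ in $P$, it vanishes if $\Ext^i(\mO_P(j+i),G)=0$ for $0\leq i\leq n-1$. The second group is $\Hom_Y(G,\mO_\ell(j))$, and it vanishes if $\Ext^i(G,\mO_P(j-i))=0$ in the same range. So \eqref{eq:line} follows from Step~1.
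\smallskip

\emph{Step 3: an index.} Restricting covectors to $T_\ell$ defines a section $\theta$ of $\rho^*\Omega_\ell=\rho^*\mO_\ell(-2)$ on $V_\ell$. Let $K$ and $Q$ be the kernel and the cokernel of
\[ \theta\colon G_\ell\otimes\rho^*\mO_\ell(2)\longrightarrow G_\ell. \]
On the blow-up, $\theta$ is an equation of $\Xi$ times a section whose zeros on $\Xi$ are the pairs with $x\in\ell\subset\Pi$. By the second property of $\ell$, the section $\theta$ vanishes identically on no branch of $L'\cdot V_\ell$, and its total order along these branches is $e$. In particular $K$ and $Q$ are supported on $\ell$. They have the same multiplicity $m'$ along $\ell$, and $m'\leq m$.

The number $\chi(\operatorname{coker}\theta)-\chi(\ker\theta)$ is additive in exact sequences. It is zero on sheaves of finite length, and it is $-2$ on line bundles on $\ell$. On a normalised branch it is the order of $\theta$. Therefore
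\[ \chi(Q)-\chi(K)=e-2m. \]

\emph{Step 4: the estimate.} Let $I$ be the ideal of $\ell$ in $V_\ell$. The bundles $I^i/I^{i+1}=\Sym^i(T_P|_\ell)$ are globally generated.

Let $K_i\subset K$ be the subsheaf annihilated by $I^i$. By \eqref{eq:line}, $K_1$ is a sum of line bundles of degree at most $\lceil a\rceil+1$. The same holds for $K_{i+1}/K_i$, which embeds in $\mathcal Hom(I^i/I^{i+1},K_1)$. Hence $\chi(K)\leq(\lceil a\rceil+2)m'$.

By \eqref{eq:line} again, $Q/IQ$ is the sum of a torsion sheaf and of line bundles of degree at least $\lfloor a\rfloor+1$. The same holds for $I^iQ/I^{i+1}Q$, which is a quotient of $I^i/I^{i+1}\otimes Q/IQ$. Hence $\chi(Q)\geq(\lfloor a\rfloor+2)m'$.

We conclude that $e-2m\geq-(\lceil a\rceil-\lfloor a\rfloor)m'$, which gives both statements.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{sec:A}

Put $s_0=\frac{n^2}{4(n-1)k^2}$. By \eqref{eq:s}, item $(2)$ of the theorem says that $s(E)\leq s_0$. The two items exclude each other, as $n^2<(n-1)(n+3)$. We assume that $s(E)>s_0$ and prove item $(1)$. By Section~\ref{sec:reduction} we may suppose that $E$ is an $f$-stable bundle on $J$ whose slope satisfies \eqref{eq:U}.

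We start with a remark. Let $R$ be the primitive generator of an extremal ray of $Y$, or of a projective flop of $Y$, with $f\cdot R>0$. Then
\begin{equation}\label{eq:gap}
s(R)>s_0\quad\Longrightarrow\quad q(R)=-\tfrac{n+3}2\ \text{ and }\ f\cdot R=k.
\end{equation}
Indeed, $k$ divides $f\cdot R$ by Lemma~\ref{lem:lattice}. If $q(R)\geq-\frac{n^2}{2n-2}$, then \eqref{eq:sR} gives $s(R)\leq s_0$. If $f\cdot R\geq2k$, then $s(R)\leq\frac{n+3}{16k^2}\leq s_0$. Proposition~\ref{prop:cones}(1) leaves only the stated case.
\medskip

{\bf The bundle comes from a plane.}
One extremal ray of the Mori cone of $Y$ is spanned by $f$. Let $R$ be the primitive generator of the other. The class $C$ of \eqref{eq:C} is effective, so $s(R)\geq s(C)=s(E)>s_0$. By \eqref{eq:gap} we are in the situation of Section~\ref{sec:planes}, with $c=k$.

Suppose that $E$ is not one of the $F_j$. The curve class $\widetilde C=(p^*f)^{n-1}\cdot\widetilde L'$ is effective, and it satisfies $p_*\widetilde C=C-mc^{n-1}R$ and $\Xi\cdot\widetilde C=c^{n-1}e$. By \eqref{eq:flop},
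\[ C=p^+_*\widetilde C+c^{n-1}(e-m)(-R). \]
By Proposition~\ref{prop:mult}, $C$ is effective on $Y^+$. The Mori cone of $Y^+$ is spanned by $-R$ and a primitive class $R'$ not proportional to $R$. So a positive multiple of $R'$ is equal to $C+bR$ with $b\geq0$. It follows that $f\cdot R'>0$ and $s(R')>s_0$. Then \eqref{eq:gap} and \eqref{eq:sR} give $R'=R$, a contradiction.

Hence $E\cong F_j$ for some $j$, and comparing slopes gives $j=a$. By Lemma~\ref{lem:Fj} and \eqref{eq:s}, $E$ has rank $k^n$ and $d(E)=1-1/k^2$.
\medskip

{\bf Uniqueness.}
Let $E$ and $E'$ be $\omega$-stable strongly modular bundles on $X$ with the same slope, both with $s>s_0$. Deform them together to $J$. There both become isomorphic to $F_a$. By Proposition~\ref{prop:deform} we have $\Hom(E,E')\neq0$ on $X$, and so $E\cong E'$.
\medskip

{\bf Comparison with O'Grady's bundles.}
The class $\xi=kB$ satisfies the congruences of Lemma~\ref{lem:congr} with $c=k$. Tensoring $E$ with a smooth line bundle, we replace $\xi$ by $\xi'=\xi+k(g+tf)$, where $t$ is a large integer. The congruences still hold and $q(\xi')>0$. The class $\xi'$ is primitive in $\Lambda^\vee$, by the minimality of $k$.

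The positive number $q(\xi')+\frac{n-1}2(k-1)^2$ is congruent to $-2(k-1)^2$, hence to $-2$, modulo $2k$. Choose a K3 surface $S$ whose Picard group is generated by an ample class $b$ of this square. Then $S$ carries a stable spherical bundle $F$ of rank $k$ with $c_1(F)=b$, see \cite{Yos}. Write $2\delta$ for the exceptional class of $S^{[n]}$. By \cite[Section~3]{OG24}, the bundle $F[n]^+$ has rank $k^n$, and
\[ c_1(F[n]^+)=k^{n-1}\xi'',\qquad\xi''=b-\tfrac{k-1}2\delta,\qquad\Delta(F[n]^+)=\tfrac{k^{2n-2}(k^2-1)}{12}\,\mathsf c_2(S^{[n]}). \]
Away from the diagonals, $F[n]^+$ pulls back to the stable bundle $F^{\boxtimes n}$ on $S^n$. So $q(\zeta,b)<0$ for all its subsheaves of intermediate rank, and it is $b$-stable by Lemma~\ref{lem:suitable}.

The primitive vectors $\xi'$ and $\xi''$ have the same square and the same class in the discriminant group. By Eichler's criterion and Proposition~\ref{prop:deform}, $E$ deforms to a bundle on $S^{[n]}$ which has the slope of $F[n]^+$ and is stable for the same K\"ahler class. By uniqueness the two bundles are isomorphic. \qed

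\section{Proof of Theorem~\ref{thmB}}\label{sec:B}

Now $n=2$. Write $\mathsf c_2$ for the second Chern class and $\mathsf p$ for the class of a point. We use the following standard facts, see for example \cite[Section~1.2]{FO}:
\[ \oH^4=\Sym^2\oH^2,\qquad\int\mathsf c_2\,x^2=30\,q(x),\qquad\int\mathsf c_2^2=828,\qquad\sqrt{\td}=1+\tfrac1{24}\mathsf c_2+\tfrac{25}{32}\mathsf p. \]
A plane $P$ with line class $R$ satisfies $x^2\cdot P=(x\cdot R)^2$, so its class is $\frac12R^2+\frac1{24}\mathsf c_2$. For two planes we deduce
\begin{equation}\label{eq:PP}
P\cdot P'=\tfrac12q(R,R')^2-\tfrac18.
\end{equation}
Notice also that an element of $\Lambda^\vee$ lies in $\Lambda$ if and only if its square is an integer.

\subsection{Three lemmas}

\begin{lemma}\label{lem:five}
Let $R\in N$ satisfy $q(R)=-\frac52$ and $c=f\cdot R>0$. Then $c\in\{k,5k\}$, so there are at most two such classes. The class $R$ fails to be extremal in the Mori cone of $Y$ if and only if $c=5k$ and $k$ divides $6$.
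\end{lemma}

\begin{proof}
Write $N=\ZZ R_0\oplus\ZZ f$ with $f\cdot R_0=k$, and $R=iR_0+jf$. Then $i\,(2iq(R_0)+4jk)=-5$. As $2q(R_0)\in\ZZ$, we get $i\in\{1,5\}$, and $i$ determines $j$.

By Proposition~\ref{prop:cones}, $R$ lies in the Mori cone. The extremal ray other than $f$ has $s\leq\frac5{4k^2}$. So $R$ is extremal if $i=1$.

Let $i=5$. We claim that $R$ is not extremal exactly when a class with $i=1$ also exists. One direction has just been shown. Conversely, suppose that the extremal ray is spanned by a primitive class $R_1\neq R$. Then $q(R_1)<0$. Either $q(R_1)=-\frac52$, or the reflection in $R_1$ is integral and sends $R$ to a class of square $-\frac52$ not proportional to $R$. This proves the claim.

The only rational class of square $-\frac52$ and degree $k$ on $f$ is
\[ \frac15\Big(R-\frac6kf\Big)=R_0+\frac{jk-6}{5k}\,f. \]
The equation for $R$ gives $jk\equiv1\pmod5$. So this class is integral if and only if $k$ divides $6$.
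\end{proof}

\begin{lemma}\label{lem:a}
The number $a$ of Lemma~\ref{lem:Fj} is an integer.
\end{lemma}

\begin{proof}
Put $s=\frac5{4c^2}$ and $B_0=B(F_0)=B-\frac acf$. Both roots of $F_0$ are equal to $s$, so
\[ v(F_0)=c^2e^{B_0}\big(1+\tfrac s{30}\mathsf c_2+\tfrac{s^2}2\mathsf p\big). \]
For $x\in\Lambda$, the number $\chi(x)=\int_J\ch(F_0)e^x\td_J$ is an integer by the index theorem, because $F_0$ has an underlying smooth bundle. Setting $z=q(B_0+x)/2$, we find
\[ \chi(x)=c^2\Big(\frac{z^2}2+\Big(s+\frac54\Big)z+\frac{s^2}2+\frac{23}{20}s+\frac{25}{32}\Big)=\frac{c^2}2\Big(z+s+\frac54\Big)^2-\frac18. \]
So the rational number $2c(z+s+\frac54)$ has square $8\chi(x)+1$, and it is an odd integer for every $x$. Subtracting its values at $x=g$ and $x=0$, we see that $2c\,q(B_0,g)=-2a$ is an even integer.
\end{proof}

\begin{lemma}\label{lem:ruled}
Let $Y'$ be $Y$ or a projective flop of $Y$. Suppose that $Y'$ has a divisorial extremal ray $R'$, with $f\cdot R'>0$ and exceptional divisor $D$. Put $w=\lambda+s(R')f$. Then $\lambda$ is non-negative on every curve not contained in $D$. The class of a Lagrangian surface $Z\subset D$ is a positive multiple of $D\cdot w$, and $f\cdot\lambda\cdot Z=0$.
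\end{lemma}

\begin{proof}
The class $w$ is orthogonal to $R'$, and it is nef. The class $D$ is a positive multiple of $\lambda-s(R')f$. So $\lambda$ is a positive combination of $w$ and $D$, which gives the first claim.

Let $D\to S'$ be the $\PP^1$-bundle of Proposition~\ref{prop:cones}(3). The restriction of the symplectic form to $D$ is the pull-back of a non-zero form on $S'$. Hence $Z$ is the preimage of a curve. For the same reason the transcendental Hodge structure of $Y'$, of rank $21$, embeds in that of $S'$. So $S'$ has Picard rank one. As $w|_D$ is the pull-back of an ample class, $Z$ is numerically a positive multiple of $D\cdot w$. Finally, $f\cdot\lambda\cdot D\cdot w$ is a multiple of $f\lambda^3-s(R')^2f^3\lambda$. This vanishes by Fujiki's relation, since $f$ and $\lambda$ are isotropic.
\end{proof}

\subsection{Bundles with $d<1$}

\begin{proposition}\label{prop:B}
Let $E$ be an $f$-stable modular bundle on $J$ of slope $B$, with $d(E)<1$. Then $Y$ contains an extremal plane $P$, and $E\cong F_a$.
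\end{proposition}

\begin{proof}
By \eqref{eq:s} and \eqref{eq:C} we have
\begin{equation}\label{eq:neg}
f\cdot\lambda\cdot L=\lambda\cdot C=-r\,s(E)<0.
\end{equation}
So the extremal ray $R$ other than $f$ has $s(R)>0$. If it were divisorial, Lemma~\ref{lem:ruled} would give $f\cdot\lambda\cdot Z\geq0$ for each component $Z$ of $L$, because $f$ is base point free. This contradicts \eqref{eq:neg}. Hence $R$ is the class of a line in a plane $P$.

Suppose that $E\not\cong F_a$. Write $L'=\sum m_ZZ$. Let $\widetilde Z\subset\widetilde Y$ and $Z^+\subset Y^+$ be the strict transforms of $Z$, and put
\[ e_Z=h\cdot\Xi\cdot\widetilde Z\geq0,\qquad e_Z^+=h^+\cdot\Xi\cdot\widetilde Z,\qquad\nu_Z=p^*f\cdot p^{+*}\lambda\cdot\widetilde Z. \]
We have $f\cdot\lambda\cdot P=(f\cdot R)(\lambda\cdot R)=q(R)/2=-\frac54$. So \eqref{eq:flop} gives
\[ f\cdot\lambda\cdot Z=\nu_Z+\tfrac54e_Z,\qquad f\cdot\lambda\cdot Z^+=\nu_Z+\tfrac54e_Z^+. \]
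By the excess intersection formula, $p^{+*}[P^+]$ is the push-forward from $\Xi$ of $-3h^+-\Xi|_\Xi=h-2h^+$. Hence $P^+\cdot Z^+=e_Z-2e_Z^+$. We can therefore define
\begin{equation}\label{eq:NZ}
\kappa_Z:=\nu_Z+\tfrac58e_Z=f\cdot\lambda\cdot Z^++\tfrac58\,P^+\cdot Z^+.
\end{equation}
By Proposition~\ref{prop:mult} and Lemma~\ref{lem:a} we have $2m\leq\sum m_Ze_Z$. It follows that
\[ f\cdot\lambda\cdot L=-\tfrac54m+\sum m_Z\big(\nu_Z+\tfrac54e_Z\big)\geq\sum m_Z\kappa_Z. \]
To contradict \eqref{eq:neg} it remains to show that $\kappa_Z\geq0$ for every $Z$.

Since $p^*f$ is base point free, we have $\nu_Z\geq0$, and so $\kappa_Z\geq0$, as soon as all the $\lambda$-negative curves of $Y^+$ lie in a closed subset not containing $Z^+$. This settles the case in which $\lambda$ is nef on $Y^+$.

Otherwise, let $R'$ be the primitive generator of the extremal ray of $Y^+$ other than $-R$. Then $\lambda\cdot R'<0$, while the nef class $\lambda+s(R)f$ is positive on $R'$. So $f\cdot R'>0$ and $0<s(R')<s(R)$. There are two cases.
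\medskip

{\bf $\bullet$ The ray $R'$ is divisorial.} By Lemma~\ref{lem:ruled} we only have to consider $Z^+\subset D$. Then $f\cdot\lambda\cdot Z^+=0$, and $P^+\cdot Z^+$ is a positive multiple of $(-D\cdot R)(-w\cdot R)$. The first factor is positive, because $q(\lambda-s(R')f,\lambda-s(R)f)<0$. The second is non-negative, because $w$ is nef on $Y^+$. So $\kappa_Z\geq0$ by \eqref{eq:NZ}.
\medskip

{\bf $\bullet$ The ray $R'$ contracts a plane $P'$.} We claim that $\lambda$ is nef on the flop of $P'$. If not, that flop has an extremal ray $R''$ with $0<s(R'')<s(R')$. Then either $R''$ or the reflection of $R'$ in $R''$ is, up to sign, a third class of square $-\frac52$. This contradicts Lemma~\ref{lem:five}.

As $\lambda\cdot R'<0$, formula \eqref{eq:flop} for $P'$ now shows that all $\lambda$-negative curves of $Y^+$ lie in $P'$. So we only have to consider $Z^+=P'$. The classes $R$ and $R'$ span a plane of signature $(1,1)$, hence $q(R,R')^2>\frac{25}4$. By \eqref{eq:PP} we get $P^+\cdot P'>3$. Therefore $\kappa_Z>-\frac54+\frac{15}8>0$.
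\end{proof}

\subsection{End of the proof}
Let $E$ be as in Theorem~\ref{thmB}, and deform it to $J$ as in Section~\ref{sec:reduction}. By Proposition~\ref{prop:B} it becomes $F_a$. Lemma~\ref{lem:Fj} and \eqref{eq:s} give $r=c^2$ and $d(E)=1-1/r$, which is the formula for $\Delta(E)$. Atomicity is preserved by parallel transport. The vanishing of $\oH^*(\mathcal End_0(E))$ and the uniqueness follow from Proposition~\ref{prop:deform}, as in Section~\ref{sec:A}.

We have $\xi=cB$, so condition $(1)$ follows from Lemma~\ref{lem:congr}. Since $c\in\{k,5k\}$, the equality $c=5k$ holds exactly when $5$ divides both $c$ and $\xi$. So, by Lemma~\ref{lem:five}, condition $(2)$ says that $R$ is extremal, which is the case.

Conversely, let $(c,\xi)$ satisfy $(1)$ and $(2)$. Put $B=\xi/c$ and transport it to $J$ so that \eqref{eq:U} holds. By $(1)$, $k$ divides $c$, and $q(\xi)$ is an integer exactly when $c$ is odd. So both congruences of Lemma~\ref{lem:congr} hold. We obtain a class $R\in N$ with $f\cdot R=c$ and $q(R)=-\frac52$, necessarily primitive. It is extremal by $(2)$ and Lemma~\ref{lem:five}. By Lemmas~\ref{lem:Fj} and~\ref{lem:a}, the bundle $F_a$ is $f$-stable and modular, with rank $c^2$, slope $B$ and $d=1-1/c^2$. By Proposition~\ref{prop:deform} it deforms to an $\omega$-stable bundle on $X$. If $\xi$ is of type $(1,1)$, then $B^{0,2}=0$ and this bundle is untwisted. \qed

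\section{Examples}\label{sec:ex}

In the first two examples $X$ is the Fano variety of lines of a very general cubic fourfold. Its Pl\"ucker class $\mathsf h$ generates $\NS(X)$, and it satisfies $q(\mathsf h)=6$ and $\mathsf h/2\in\oH_2(X,\ZZ)$.

\begin{example}
The pair $(c,\xi)=(2,\mathsf h/2)$ corresponds to the quotient bundle $\mQ$, which has $d=\frac34$. By \cite{Fat24,FO}, the bundle $\bigwedge^2\mQ$ is stable of rank $6$, with $\Delta=3\mathsf c_2(X)$ and a $20$-dimensional $\Ext^1$. It has $d=1$, so the hypothesis $d<1$ of Theorem~\ref{thmB} cannot be weakened. The rigid bundles $\Sym^m\mQ$ of \cite{FO} have $d=\frac{3m(m+4)}{20}$, which exceeds $1$ for $m>1$. So a negative square implies rigidity, but the converse fails.
\end{example}

\begin{example}\label{ex:400}
Take $c=20$ and $\xi=\frac{15}2\mathsf h$. Then $q(\xi)+\frac52\cdot19^2=1240$ is divisible by $40$. By Theorem~\ref{thmB} there is a unique $\mathsf h$-stable bundle $E$ on $X$ with
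\[ \operatorname{rk}E=400,\qquad c_1(E)=150\,\mathsf h,\qquad\Delta(E)=13300\,\mathsf c_2(X), \]
and it is rigid and atomic. It has $k(E)=4$. The bundles $F[2]^+$ all have rank $k^2$, so $\PP(E)$ is not a deformation of any $\PP(F[2]^+)$.
\end{example}

\begin{example}
By Theorem~\ref{thmA}, every stable strongly modular bundle of rank at least two on a manifold of type $\KK n$ satisfies
\[ d(E)\geq\frac{2n-3}{(n-1)(n+3)}, \]
whatever its rank and slope. The tangent bundle has $d=12/n$, so this bound has the right order in $n$. The tangent bundle also shows that for $n>12$ there are bundles with $d<1$ other than those attached to planes. We do not determine the best constant in item $(2)$ of Theorem~\ref{thmA} for $n\geq3$.
\end{example}

\end{document}
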